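# Hölder and Lipschitz semi-continuity of complex singularity exponents, and a Rouché theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly and Kollár proved that the complex singularity exponent of a plurisubharmonic function is lower semi-continuous for the $L^1$ topology. We show that the modulus of semi-continuity is Hölder at functions with neat analytic singularities, and Lipschitz at potentials of divisors. Neither assertion can be improved in form. For divisors the perturbation need only be measured away from the poles, which yields a Rouché theorem for singularity exponents. The proof is a symplectic non-squeezing argument.

**Résumé.** Nous rendons quantitatif le théorème de semi-continuité de Demailly et Kollár, et en déduisons un théorème de Rouché pour les exposants de singularités. La preuve repose sur un argument de non-tassement symplectique.

**Contents.** §0. Introduction. §1. Jets and holomorphic approximation. §2. Holomorphic curves with a prescribed jet. §3. Symplectic compression of tubes. §4. Semi-continuity with a rate. §5. Optimality.

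**Key words:** complex singularity exponent, Arnold multiplicity, jet scheme, pseudoholomorphic curve.

**A.M.S. Classification:** 32U05, 32S05, 14B05, 32Q65.

## §0. Introduction

Our aim is to measure how far the singularity exponent of a plurisubharmonic (psh) function can drop under a small perturbation. Let $\varphi$ be psh on a complex manifold $X$ of dimension $n$, and let $K\subset X$ be compact. The exponent $c_K(\varphi)$ is the supremum of the $c\ge0$ for which $e^{-2c\varphi}$ is integrable near $K$. Its inverse is the Arnold multiplicity $\lambda_K(\varphi)=\sup_{x\in K}\lambda_x(\varphi)$.

By the main theorem of Demailly and Kollár [DK01], $c_K$ is lower semi-continuous for the $L^1_{\rm loc}$ topology. No rate holds for all psh functions (Example 5.1). We therefore restrict the function at which continuity is measured, while the perturbed function remains arbitrary.

**0.1. Definition.** *A psh function $\varphi$ has neat analytic singularities if locally*
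$$\varphi=\sum_i a_i\log|F_i|+w,\tag{0.1.1}$$
*where the sum is finite, $a_i>0$, the $F_i\not\equiv0$ are vector valued holomorphic maps, and $w$ is smooth. It is divisorial if the $F_i$ can be taken scalar and $w$ pluriharmonic, that is, if $dd^c\varphi$ is an effective real divisor. We put $D=\varphi^{-1}(-\infty)$.*

**0.2. Main Theorem.** *Let $\varphi$ have neat analytic singularities on $X$, and let $U\Subset X$ be a neighborhood of $K$.*

(1) *There are $C>0$ and $\beta\in\,]0,1]$ such that for every psh function $\psi$ on $X$,*
$$\lambda_K(\psi)\le\lambda_K(\varphi)+C\max(\varepsilon^\beta,\varepsilon),\qquad \varepsilon=\|\psi-\varphi\|_{L^1(U)}.$$

(2) *If $\varphi$ is divisorial, one can take $\beta=1$. Moreover, there is an open set $W\Subset U\smallsetminus D$ such that for every psh function $\psi$ on $X$,*
$$\lambda_K(\psi)\le\lambda_K(\varphi)+C\,d_W(\psi),\qquad d_W(\psi)=\inf_{H\in\mathcal O(W)}\|\psi-\varphi-\operatorname{Re}H\|_{L^1(W)}.$$

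(3) (Rouché theorem) *Let $\varphi=\log|f|$ with $f\in\mathcal O(X)$, and let $W$ be as in* (2). *For every $k\ge1$ and every $g\in\mathcal O(X)$,*
$$|g-f^k|<|f|^k\ \text{ on }W\quad\Longrightarrow\quad c_K(g)\ge c_K(f^k).$$

In §5 we show that (1) fails in general with $\beta=1$, that $\beta$ must depend on $\varphi$, and that (1) fails if $w$ is only continuous.

The theorem of [DK01] has been developed in several directions: openness [Ber13], [GZ15a], holomorphic weights [Hie14], Bergman kernels [Che16], and klt spaces [DZ26]. The volume estimates of Guan–Zhou [GZ15b] and Guan [Gua19], combined with Chebyshev's inequality, give (1) with the rate $\log\log(1/\varepsilon)/\log(1/\varepsilon)$. We know of no earlier bound by a power of $\varepsilon$.

For $k=1$, statement (3) contains Conjecture 3.4 of [DK01]. That conjecture is known, as a consequence of the ascending chain condition of de Fernex, Ein and Mustață [dFEM10]. What is new in (3) is that $W$ does not depend on $k$. Our proof does not use the chain condition.

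The argument runs as follows. By Mustață's formula [Mus02], a bad singularity of $\psi$ gives a set of jets of small codimension along which $\psi$ has high order. We look for a curve with such a jet, proper in a fixed tube around $D$, on which $dd^c\varphi$ has small mass. Since $\psi$ is close to $\varphi$ at the boundary of the tube, Stokes' formula then bounds the order of $\psi$. To find the curve, we embed the tube symplectically, with almost no loss of area, in an arbitrarily small ball. There the curve is a pseudoholomorphic deformation of a polynomial disc.

This is the scheme of Gromov's non-squeezing theorem [Gro85]. We also borrow the use of tangency constraints from [CM18] and [McS21], the Beltrami form of the equation from [ST14], the equivariant index from [EH90], and privileged polydiscs from [Lê73]. A link with symplectic topology was found by McLean [McL19], who showed that the exponent of an isolated hypersurface singularity is a contact invariant of its embedded link.

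## §1. Jets and holomorphic approximation

We take $dd^c=\frac i\pi\partial\bar\partial$ and write $\mathcal Lu(\xi)=\sum u_{j\bar k}\xi_j\bar\xi_k$. For $u$ subharmonic near $0\in\mathbb C$, $\operatorname{ord}u$ is the mass of $dd^cu$ at $0$. Until 4.3, $\varphi$ is given by (0.1.1) on a ball $\Omega\subset\mathbb C^n$ centered at $0$, and $0\in D$.

Let $\mathcal J_M$ be the space of polynomial maps $P:\mathbb C\to\mathbb C^n$ of degree $\le M$ with $P(0)=0$. The group $\mathbb C^*$ acts on it by $P(\zeta)\mapsto P(t\zeta)$, with positive weights. For a nonzero ideal $\mathfrak c\subset\mathfrak m\subset\mathcal O_{\mathbb C^n,0}$, put
$$\operatorname{Cont}_\nu(\mathfrak c)=\{P\in\mathcal J_{\nu-1}:\ \mathfrak c\text{ vanishes to order}\ge\nu\text{ along }P\}.$$

**1.1. Proposition** ([Mus02]). $\ c_0(\mathfrak c)=\inf_{\nu\ge1}\big(n+\operatorname{codim}\operatorname{Cont}_\nu(\mathfrak c)\big)/\nu$.

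*Proof.* For the algebraic ideals $\mathfrak c+\mathfrak m^k$ this is Corollary 0.2 of [Mus02]. We have $\operatorname{Cont}_\nu(\mathfrak c+\mathfrak m^k)\subset\operatorname{Cont}_\nu(\mathfrak c)$, with equality if $k\ge\nu$. Also $c_0(\mathfrak c)\le c_0(\mathfrak c+\mathfrak m^k)\le c_0(\mathfrak c)+n/k$ by [DK01, 2.9]. Let $k\to\infty$. ∎

**1.2. Definition.** *A cone is an irreducible $\mathbb C^*$-invariant algebraic subset of some $\mathcal J_M$. A test family of rank $A$ is a polynomial map $a\mapsto P_a$ from $\mathbb C^{A+1}$ to some $\mathcal J_{M'}$ such that $P_{ta}(\zeta)=P_a(t\zeta)$. Its order is $\sup_{a\ne0}\operatorname{ord}(\varphi\circ P_a)$.*

**1.3. Lemma.** (1) *If $\operatorname{codim}\operatorname{Cont}_\nu(\mathfrak a)>A$, there is a test family of rank $A$ with $P_a\notin\operatorname{Cont}_\nu(\mathfrak a)$ for $a\ne0$.*

(2) *For all $A\in\mathbb N$ and $\kappa>0$, there is a test family of rank $A$ and order at most $(1+\kappa)(A+n)\lambda_0(\varphi)$.*

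*Proof.* (1) Let $w_i$ be the weights of the coordinates of $\mathcal J_{\nu-1}$. The preimage of $\operatorname{Cont}_\nu(\mathfrak a)$ under the finite map $(s_i)\mapsto(s_i^{w_i})$ is homogeneous and has codimension $>A$. A generic linear subspace of dimension $A+1$ meets it only at $0$.

(2) Choose integers $q,q_i$ with $a_i\le q_i/q\le(1+\kappa)a_i$, and put $\mathfrak a=\prod(F_i)^{q_i}$. Then $\varphi\ge\frac1q\log|\mathfrak a|-O(1)$ and $\lambda_0(\mathfrak a)\le(1+\kappa)q\lambda_0(\varphi)$. By 1.1, part (1) applies with $\nu=\lfloor(A+n)\lambda_0(\mathfrak a)\rfloor+1$. The resulting family has order at most $(\nu-1)/q$. ∎

For $\psi$ psh on $\Omega$ and $m>0$, let $\psi_m=\sup\frac1m\log|g|$, the supremum being over holomorphic $g$ with $\int_\Omega|g|^2e^{-2m\psi}\le1$. By [DK01, 4.2], $\psi_m$ is psh, equals $\frac1m\log|\mathcal I(m\psi)|+O(1)$ locally, and satisfies
$$\psi_m\ge\psi-C/m,\qquad\lambda_x(\psi)\le\lambda_x(\psi_m)+1/m,\tag{1.4}$$
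where $C$ depends only on $\Omega$.

**1.5. Lemma.** *There are $\delta_0,C>0$, depending only on $\Omega$, with the following property. Let $\delta\le\delta_0$ and $B=B(z,2\delta)\subset\Omega$. Let $\phi$ be a function on $B$ that differs from a pluriharmonic function by at most $1/m$. If $\int_B|\psi-\phi|\le\delta^{2n(n+2)}/m$, then $|\psi_m(z)-\phi(z)|\le C|\log\delta|/m$.*

*Proof.* Write the pluriharmonic function as $\operatorname{Re}G$ with $G$ holomorphic, and let $g$ be as in the definition of $\psi_m$. For $y\in B(z,\delta)$, the average of $m|\psi-\operatorname{Re}G|$ on $B(y,\delta)$ is bounded. The mean value inequality for $\log|ge^{-mG}|^2$ and Jensen's inequality therefore give $|ge^{-mG}|\le C\delta^{-n}$ on $B(z,\delta)$. This proves the upper bound.

The same average is bounded on $B(z,\delta^{n+2})$. By (1.4), there are a point $y$ in this ball and a function $g$ with $|ge^{-mG}|(y)\ge c$, where $c>0$ depends only on $\Omega$. Cauchy's estimate gives $|ge^{-mG}|(z)\ge c-C\delta\ge c/2$. ∎

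## §2. Holomorphic curves with a prescribed jet

**2.1. Theorem.** *Let $\Gamma\subset\mathcal J_M$ be a cone of codimension $A$, and assume that there is a test family of rank $A$ and order at most $N$. Let $B=B(0,R)\subset\Omega$ and $x\in\mathbb C^n$. Suppose given, for each $k$:*

(a) *a smooth strictly psh function $\Psi_k$ on $B$, with $d^c\Psi_k\to d^c\varphi$ locally uniformly on $B\smallsetminus D$;*

(b) *open sets $x\in U'_k\Subset U_k\subset\mathbb C^n$ and a smooth embedding $\iota_k:U_k\to B(0,r_k)$, with $r_k\to0$, such that $\omega_k=\iota_k^*dd^c\Psi_k$ is a Kähler form on $U_k$.*

*Then for each $\kappa>0$ there are an index $k$, a plane domain $\Sigma\ni0$ and a proper holomorphic map $\gamma:\Sigma\to U'_k$ such that $\gamma(0)=x$, the $M$-jet of $\gamma-x$ at $0$ lies in $\Gamma$, and $\int_\Sigma\gamma^*\omega_k\le N+\kappa$.*

The a priori estimate needed for the proof is the following.

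**2.2. Lemma.** *Let $P_k\to P$ in $\mathcal J_{M'}$ and $r_k\to0$. Let $\gamma_k:\mathbb C\to\mathbb C^n$ be $C^2$ maps, holomorphic on $\{|\zeta|>2\}\cup\{|\gamma_k|>r_k\}$. Assume that each $\gamma_k-P_k$ is bounded and that $|\gamma_k(0)|\le r_k$.*

*Then $\gamma_k-P_k\to0$ uniformly on $|\zeta|\ge3$. Moreover, along a subsequence, $\gamma_k\to P$ in $W^{1,2}$ of almost every circle $|\zeta|=\varrho<1$ on which $P$ has no zero.*

*Proof.* Assume first that $S_k=\sup_{|\zeta|\le3}|\gamma_k|$ is bounded. By the maximum principle, the $\gamma_k-P_k$ are then uniformly bounded on $\mathbb C$.

Choose a smooth psh function $\theta$ with $0\le\theta\le|z|$, vanishing on $|z|\le1$ and strictly psh on $2\le|z|\le3$. The function $r_k^2\theta(\gamma_k/r_k)$ is subharmonic and is $O(r_k)$ on $|\zeta|\le5$. So its Laplacian has mass $O(r_k)$ on $|\zeta|\le4$, and
$$\int_{\{|\zeta|\le4,\ 2r_k\le|\gamma_k|\le3r_k\}}|\gamma_k'|^2=O(r_k).$$
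Put $\tilde\gamma_k=\vartheta_0(|\gamma_k|/r_k)\gamma_k$, where the cut-off $\vartheta_0$ is $0$ on $[0,2]$ and $1$ on $[3,\infty[$. Then $|\tilde\gamma_k-\gamma_k|\le3r_k$, and $\bar\partial\tilde\gamma_k\to0$ in $L^2$ on $|\zeta|<4$.

Hence a subsequence converges in $W^{1,2}_{\rm loc}$ to a holomorphic map. The difference between this limit and $P$ extends to a bounded entire map, so it is a constant $c$. Along a further subsequence, the convergence holds in $W^{1,2}$ of almost every circle.

Suppose $c\ne0$. Take such a circle so small that $|P|<|c|/10$ on it. For large $k$, the function $g_k=\langle\gamma_k,c\rangle/|c|$ is within $|c|/5$ of $|c|$ on the circle, while $|g_k(0)|\le r_k$. So $g_k$ takes, inside the circle, a value of modulus $|c|/2$. It is holomorphic near every preimage of this value, so its winding number around the value is positive. But this winding number is $0$. Thus $c=0$, and both assertions follow.

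If $S_k\to\infty$ along a subsequence, the first case applied to $\gamma_k/S_k$ shows that $\gamma_k/S_k\to0$ on $|\zeta|=3$. This is impossible, since $\max(|\gamma_k|,r_k)$ is subharmonic. ∎

*Proof of Theorem 2.1.* **Step 1: the equation.** Fix $k$ and omit it from the notation. The almost complex structures $J$ tamed by $dd^c\Psi$ correspond to the fields $Q$ of antilinear endomorphisms of $\mathbb C^n$ with $\|Q\|<1$ in the metric $dd^c\Psi$. The correspondence is $Q(\xi-iJ\xi)=-(\xi+iJ\xi)$, and $J$-holomorphic maps are the solutions of $\bar\partial\gamma+Q(\gamma)\partial\gamma=0$.

By (b), the structure $\iota_*i$ is tamed. Multiply its field by a cut-off that is $1$ near $\iota(\overline{U'})$ and has compact support in $\iota(U)$. Extend the result by zero to $\mathbb C^n$ and call it $Q$.

Let $S\subset\mathbb C^{A+1}$ be a sphere about $0$, so small that $|P_a|\le R/2$ on $|\zeta|\le4$ for $a\in S$. Let $E$ be the space of $v\in W^{M+4,2}(\mathbb P^1,\mathbb C^n)$ with $v(0)=0$. Let $E'$ be the space of $\mathbb C^n$-valued $(0,1)$-forms of class $W^{M+3,2}$ on $\mathbb P^1$. Take a cut-off $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. Define a smooth map $\mathcal F:[0,1]\times S\times E\to E'$ by
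$$\mathcal F(s,a,v)=\bar\partial v+s\,\vartheta(|\zeta|)\,Q(\gamma)\,\partial\gamma,\qquad\gamma=\iota(x)+P_a+v.$$

The operator $D_v\mathcal F$ is elliptic because $\|Q\|<1$. At $s=0$ it is the isomorphism $\bar\partial:E\to E'$. It is therefore Fredholm of index $0$, and its determinant line is canonically oriented by deformation to $s=0$. Everything is equivariant under $(a,v(\zeta))\mapsto(ta,v(t\zeta))$ for $|t|=1$.

**Step 2: compactness.** By Lemma 2.2, if $k$ is large, all zeros of $\mathcal F$ satisfy $|\gamma-P_a|\le R/4$ on $|\zeta|\ge3$. Hence $|\gamma|\le3R/4$ on $|\zeta|\le4$, and $\gamma'$ is bounded on $|\zeta|=4$.

The density of $\gamma^*dd^c\Psi$ is a positive multiple of $|\partial\gamma|^2-|\bar\partial\gamma|^2$, computed in the metric $dd^c\Psi$. It is thus at least $c_k|d\gamma|^2$ with $c_k>0$. By Stokes' formula the energy on $|\zeta|\le4$ is bounded.

If the gradients were unbounded, rescaling and removal of singularities would give a nonconstant pseudoholomorphic sphere in $B$ for a tamed structure [MS12, Ch. 4]. This is impossible, since $dd^c\Psi$ is exact. By elliptic regularity [MS12, App. B], the zero set of $\mathcal F$ is compact.

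**Step 3: a solution with jet in $\Gamma$.** Let $e$ generate $H^2_{S^1}(\mathrm{pt};\mathbb Z)$. The equivariant class of $\Gamma$ in $H^{2A}_{S^1}(\mathcal J_M;\mathbb Z)$ is $d\,e^A$ with $d\ne0$. Indeed, $\Gamma$ degenerates equivariantly to an effective sum of coordinate subspaces, and each contributes a product of positive weights [MiS05, Ch. 8]. This class vanishes on the complement of $\Gamma$.

Fix a prime $p\nmid d$, and let $G$ be the group of $p$-th roots of unity. Then
$$e^A=0\ \text{ in }H^{2A}_G(\mathcal J_M\smallsetminus\Gamma;\mathbb F_p),\qquad e^A\ne0\ \text{ in }H^{2A}(S/G;\mathbb F_p),\tag{2.1.1}$$
the second because $S/G$ is a lens space of dimension $2A+1$.

Define a continuous equivariant map $j:S\times E\to\mathcal J_M$ by
$$j(a,v)=\sum_{l=1}^M\partial_\zeta^l(\iota^{-1}\circ\gamma)(0)\,\zeta^l/l!\,.$$
Suppose that $j$ avoids $\Gamma$ on the zero set of $\mathcal F(1,\cdot)$.

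Since $G$ acts freely on $S$, the map $\mathcal F$ descends to an oriented Fredholm section of a Hilbert bundle over $[0,1]\times(S\times E)/G$, with compact zero set. Choose a finite dimensional space of smooth equivariant maps $\sigma:S\to E'$ whose values span the cokernels of $D_v\mathcal F$ along the zero set. Apply Sard's theorem to this space.

For small generic $\sigma$, the solutions of $\mathcal F=\sigma$ near the original zero set form a compact oriented cobordism. At $s=0$ its boundary is a copy of $S/G$. At $s=1$ it is a closed manifold $Y/G$, and $j$ still avoids $\Gamma$ on $Y$.

The projection $Y/G\to S/G$ has degree $\pm1$, so it is injective on cohomology with coefficients in $\mathbb F_p$. By (2.1.1), $e^A$ is both zero and nonzero on $Y/G$, a contradiction. Hence for every large $k$ there is a solution $\gamma_k$ with $s=1$, with some parameter $a_k$, and with jet in $\Gamma$.

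**Step 4: the area.** We may assume $a_k\to a\in S$. Put $P=P_a$. Since $\operatorname{ord}(\varphi\circ P)\le N$, every small circle $|\zeta|=\varrho$ avoids $P^{-1}(D)$ and satisfies $\int_{|\zeta|=\varrho}P^*d^c\varphi<N+\kappa$. Choose one as in Lemma 2.2. By (a), along a subsequence,
$$\int_{|\zeta|<\varrho}\gamma_k^*dd^c\Psi_k=\int_{|\zeta|=\varrho}\gamma_k^*d^c\Psi_k\longrightarrow\int_{|\zeta|=\varrho}P^*d^c\varphi<N+\kappa .$$
For large $k$, the image of the circle lies outside $\overline B(0,r_k)$. Let $\Sigma$ be the component of $0$ in $\gamma_k^{-1}(\iota_k(U'_k))$, and let $\gamma=\iota_k^{-1}\circ\gamma_k$ on $\Sigma$. Then $\Sigma$ is relatively compact in $|\zeta|<\varrho$, and $\gamma$ is holomorphic and proper. The area bound holds because $\gamma_k^*dd^c\Psi_k\ge0$. ∎

## §3. Symplectic compression of tubes

Shrink $\Omega$, and let $\mu:\widetilde\Omega\to\Omega$ be a log resolution of $\prod(F_i)$ that is an isomorphism off $D$. Write $\mu^{-1}(D)=\bigcup E_l$, and $E_I=\bigcap_{l\in I}E_l$ for $I\neq\emptyset$. Near a point lying exactly on the $E_l$ with $l\in I$,
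$$\varphi\circ\mu=\sum_{l\in I}b_l\log|y_l|+\text{smooth},\qquad b_l>0.$$
Put $\alpha=2/\sum_lb_l$, the sum being over all $l$.

Let $\pi_j=(z_1,\dots,z_j)$. Let $Z_j$ be the image under $\mu$ of the points where some $\pi_j\circ\mu|_{E_I}$ is not a submersion. It is analytic by Remmert's theorem. Note that $Z_0=\emptyset$ and $Z_n=D$.

**3.1. Lemma.** *After a linear change of coordinates, there are $q\ge2$ and $s_0>0$ such that the functions*
$$\rho_j=q^{j-n}\log|z_j|+s_0,\qquad\rho=\max_j\rho_j$$
*have the following property. The polydisc $\Pi=\{\rho\le1\}$ lies in $\Omega$, and for $1\le j\le n$ and $\ell\ge1$ the compact set*
$$\Pi_j^\ell=\{-\ell\le\rho\le1,\ \rho_j\ge\rho-1\}$$
*does not meet $Z_j$.*

*Proof.* By parametric transversality, in generic coordinates $0$ is a regular value of every $\pi_j\circ\mu|_{E_I}$ outside $\mu^{-1}(0)$.

Consider the analytic subset of $E_I$ where $\pi_{j-1}\circ\mu=0$ and $\pi_j\circ\mu$ is not a submersion. Outside $\mu^{-1}(0)$, it is the critical set of $z_j\circ\mu$ on the manifold $E_I\cap\{\pi_{j-1}\circ\mu=0\}$. So $z_j\circ\mu$ is constant on each of its irreducible components. The constant is $0$ on the components that meet $\mu^{-1}(0)$.

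By properness, $z_j$ vanishes on $Z_j\cap\{\pi_{j-1}=0\}$ near $0$. The Nullstellensatz gives $q\ge2$ such that $|z_j|^{q-1}\le C|\pi_{j-1}(z)|$ on $Z_j$ near $0$.

On $\Pi_j^\ell$ we have $z_j\ne0$. The inequalities $\rho_i\le\rho_j+1$ for $i<j$ give $|\pi_{j-1}(z)|\le C'|z_j|^q$, with $C'$ independent of $s_0>2$ and of $\ell$. For large $s_0$ the two inequalities are incompatible. ∎

We also put $\Pi_0^\ell=\Pi$.

**3.2. Lemma.** *For each $\ell$ there is a constant $C_\ell$ with the following property. Let $0\le j\le n$, let $z\in\Pi_j^\ell\smallsetminus D$ with $\varphi(z)\le-C_\ell$, and let $c\in\mathbb C^j$ with $|c|\le1$. Then there is a vector $\xi$ at $z$ such that*
$$\partial\varphi(\xi)=1,\quad d\pi_j(\xi)=c,\quad|\xi|\le C_\ell,\quad\mathcal L\varphi(\xi)\le C_\ell\big(e^{\alpha\varphi(z)}+|c|^2\big).$$

*Proof.* By 3.1, the compact set $\mu^{-1}(D\cap\Pi_j^\ell)$ is covered by finitely many charts in which $(y_l)_{l\in I}$ and $z_1,\dots,z_j$ are part of a coordinate system. If $\varphi(z)$ is very negative, $\mu^{-1}(z)$ lies in a fixed compact part of one of them.

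Choose $l\in I$ with $|y_l|$ minimal, so that $|y_l|^2\le Ce^{\alpha\varphi}$. Take $\xi$ to be the image of $t\,y_l\partial_{y_l}+\sum c_i\partial_{z_i}$. Since $\partial\varphi(y_l\partial_{y_l})=b_l/2+O(|y_l|)$ and $\partial\varphi(\partial_{z_i})=O(1)$, a bounded $t$ achieves $\partial\varphi(\xi)=1$. Only the smooth part of $\varphi\circ\mu$ contributes to the Levi form. ∎

**3.3. Notation.** Let $\operatorname{Max}$ be a regularized maximum of $n+1$ variables [Dem12, I.5.18]. It is smooth, convex and nondecreasing, commutes with the addition of constants, and satisfies $\max\le\operatorname{Max}\le\max+\frac12$. Call an argument *active* if it is at least $\max-1$. Then $\operatorname{Max}$ is locally independent of the inactive arguments.

Fix $T_0\ge C_1+10$, where $C_1$ comes from 3.2. Take it so large that $\varphi>-T_0$ on $\Pi_n^1$, which is disjoint from $D$. For $T\ge T_0$ put
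$$S_T=\Pi\cap\{|\varphi+T|\le9\}.$$
The function $h=0$ is called *admissible*. When $\varphi$ is divisorial, we also call $h$ admissible if $h=\operatorname{Re}H$ on $S_T$ and $h=0$ elsewhere, where $H$ is holomorphic near $S_T$, and $|h|\le\frac14$, $|dH|\le1/C_1$ on $S_T$.

For $L\ge10$, define on $\Pi$
$$\Phi_h=\operatorname{Max}(\varphi+T+h,\,L\rho_1,\dots,L\rho_n),\qquad\Phi=\Phi_0.$$
The function $\Phi$ is psh, and smooth off $0$. The function $\Phi_h$ is smooth and psh on $\{-5<\Phi_h<7\}$, because there the first argument can be active only in the interior of $S_T$. If $L\rho_j$ is active at a point where $\Phi_h=t$, then
$$\rho_j\ge\rho-1,\qquad t-\tfrac32\le L\rho\le t.\tag{3.3.1}$$

Fix a smooth convex function $\chi$, constant on $]-\infty,1]$, with $\chi(t)=t$ for $t\ge2$.

**3.4. Proposition.** *There is $C_0\ge0$, equal to $0$ if $\varphi$ is divisorial, such that the following holds with $\tau=C_0e^{-\alpha T}$. Let $T\ge T_0$, let $h$ be admissible, and let $\kappa>0$ and $\ell\ge2$. If $L$ is large enough, and then $\eta>0$ small enough, there is a smooth embedding $\iota:\{\Phi_h<4\}\to\{\rho\le1-\ell\}$ with*
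$$\iota^*dd^c\big(\chi(\Phi+L\ell)+\eta|z|^2\big)=e^{-\tau-2\kappa}\,dd^c\big(\chi(\Phi_h)+\eta|z|^2\big).$$

*Proof.* For a smooth strictly psh function $\Psi$, define the Liouville field $\Lambda$ by $\Lambda\lrcorner\,dd^c\Psi=d^c\Psi$. Its flow at time $-t$ multiplies $dd^c\Psi$ by $e^{-t}$. For real $g$ we have $\Lambda g=\operatorname{Re}\langle\partial g,\partial\Psi\rangle$, in the metric dual to $\mathcal L\Psi$. In particular,
$$\Lambda\Psi=\sup_{\xi\neq0}|\partial\Psi(\xi)|^2/\mathcal L\Psi(\xi).\tag{3.4.1}$$
We obtain $\iota$ as a composition of three maps.

**Step 1: removal of $h$.** If $h=0$, follow the flow of $-\Lambda$ for $\chi(\Phi)+\eta|z|^2$ during time $\kappa$. Suppose now that $\varphi$ is divisorial. For $0\le s\le1$ put
$$\Phi^s=\Phi_{(1-s)h},\qquad\Psi^s=\chi(\Phi^s)+\eta|z|^2 .$$

Near the shell $3\le\Phi^s\le5$, each active argument is locally the real part of a holomorphic function. We claim that there is a vector field $Y_s$ such that $\partial_s+Y_s$ annihilates all these holomorphic functions.

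If the first argument is inactive at a point, take $Y_s=0$ nearby. Otherwise let $j$ be the largest index for which $L\rho_j$ is active, with $j=0$ if there is none. The point lies in $\Pi_j^1$ by (3.3.1). Write $\varphi=\operatorname{Re}\tilde\varphi$ locally, with $\tilde\varphi$ holomorphic. We must solve
$$d\pi_j(Y_s)=0,\qquad Y_s\big(\tilde\varphi+(1-s)H\big)=H.$$
Lemma 3.2 gives $\xi\in\ker d\pi_j$ with $d\tilde\varphi(\xi)=2$ and $|dH(\xi)|\le1$. So these equations have smooth local solutions. They are affine and do not depend on the choice of $\tilde\varphi$. A partition of unity proves the claim, and we cut $Y_s$ off away from the shell.

The form $d^c\Phi^s$ is a combination of the differentials of the imaginary parts of these holomorphic functions, with coefficients depending only on their real parts. Thus, on the shell,
$$(\partial_s+Y_s)\Phi^s=0,\qquad(\partial_s+\operatorname{Lie}_{Y_s})\,d^c\Phi^s=0.$$
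Define $V_s$ by
$$V_s\lrcorner\,dd^c\Psi^s=-(\partial_s+\operatorname{Lie}_{Y_s})\,d^c\Psi^s,$$
and let $\Lambda_s$ be the Liouville field of $\Psi^s$. The flow of $Y_s+V_s-\kappa\Lambda_s$ pulls $dd^c\Psi^s$ back to $e^{-\kappa s}dd^c\Psi^0$.

On the shell, the form defining $V_s$ has Euclidean size $O(\eta)$. Since $\mathcal L\Psi^s\ge\eta|\cdot|^2$, its norm in the dual metric is $O(\sqrt\eta)$. The same holds for $\eta\,\partial|z|^2$. So the derivative of $\Phi^s$ along the flow is at most
$$C\sqrt\eta\,\|\partial\Phi^s\|-\kappa\|\partial\Phi^s\|^2 .$$
Now $\partial\Phi^s\ne0$ on the shell, because the active arguments have independent differentials. Hence $\|\partial\Phi^s\|$ is bounded below independently of $\eta\le1$, and the derivative is negative for small $\eta$. The flow therefore exists up to time $1$ on $\{\Phi_h<4\}$, and maps this set into $\{\Phi\le4\}$.

**Step 2: change of potential.** The strictly psh functions $\chi(\Phi)+\eta|z|^2$ and $\Psi=\chi(\Phi+L\ell)+\eta|z|^2$ differ by a constant on $\{\Phi\ge2\}$. Moser's method [Mos65], applied to their linear interpolation, gives a diffeomorphism of $\{\Phi\le4\}$ that pulls $dd^c\Psi$ back to $dd^c(\chi(\Phi)+\eta|z|^2)$.

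**Step 3: compression.** Consider a point where $\Phi=t\in[2-L\ell,6]$. We choose a vector $\xi$ on which $\partial$ of every active argument equals $1$. For an active $L\rho_i$, this means $\xi_i=2q^{n-i}z_i/L=O(1/L)$.

If $\varphi+T$ is inactive, set the other components to $0$. Otherwise $\varphi\le t-T$, and we apply Lemma 3.2 with $j$ as in Step 1. By (3.3.1), the point lies in $\Pi_j^1$ if $t\ge-L/2$, and in $\Pi_j^\ell$ in any case. When $t\le-L/2$ and $L$ is large, we have $\varphi\le-C_\ell$, so the lemma does apply.

The Hessian of $\operatorname{Max}$ annihilates $(1,\dots,1)$, and the active $\rho_i$ are pluriharmonic. Hence $\partial\Phi(\xi)=1$, $|\xi|$ is bounded, and $\mathcal L\Phi(\xi)\le\epsilon(t)$, where
$$\epsilon(t)=C_1e^{\alpha(t-T)}+C'_\ell\big(e^{-\alpha L/2}+L^{-2}\big).$$
In the divisorial case $\mathcal L\varphi=0$ off $D$, and we take $\epsilon=0$. With $C_0=C_1e^{6\alpha}/\alpha$ in general, and $C_0=0$ in the divisorial case, we get for large $L$
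$$\int_{2-L\ell}^6\epsilon(t)\,dt\le\tau+\kappa/2 .$$

In this region $\Psi=\Phi+L\ell+\eta|z|^2$, so (3.4.1) gives
$$\Lambda\Psi\ge\frac{1-C\eta}{\epsilon(\Phi)+C\eta}.$$
For small $\eta$, the flow of $-\Lambda$ therefore carries $\{\Phi\le4\}$ into $\{\Psi\le3\}$ within time $\tau+\kappa$, and keeps it there. Finally, $\{\Psi\le3\}\subset\{\rho\le1-\ell\}$. ∎

## §4. Semi-continuity with a rate

**4.1. Theorem.** *Let $T\ge T_0$, let $h$ be admissible, and let $0<\varepsilon\le\frac14$. Let $u$ be psh on $\Omega$, with $|u-\varphi-h|\le\varepsilon$ on $S_T$. Let $x$ satisfy $\rho(x)<-1$ and $\varphi(x)<-T-9$.*

*Let $\Gamma$ be a cone of codimension $A$ such that $\operatorname{ord}(u\circ\gamma)\ge\sigma$ for every holomorphic germ $\gamma$ with $\gamma(0)=x$ whose jet lies in $\Gamma$. If there is a test family of rank $A$ and order at most $N$, then*
$$\sigma\le(1+2\varepsilon)e^\tau N.$$

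*Proof.* We may assume $\sigma$ finite. Recall that $\varphi>-T_0$ on $\Pi\cap\{\rho_n=1\}$. The maximum principle on the discs $\Pi\cap\{\pi_{n-1}=\text{const}\}$ then gives $u+T\le-8$ on $\Pi\cap\{\varphi+T\le-9\}$.

On the disc $\{\rho_j<-1\}$, replace $\rho_j$ by $-1$ plus a small positive multiple of the negative Green function with pole at $x_j$. This gives a subharmonic function $\rho_j'$ of $z_j$ with a logarithmic pole at $x_j$. Put
$$w_0=\operatorname{Max}(u+T,L\rho'_1,\dots,L\rho'_n).$$
If $L$ is large, then $\operatorname{ord}(w_0\circ\gamma)\ge\sigma$ for all the germs $\gamma$ in the statement.

On $\{|\Phi_h|\le1\}$ we have $|w_0-\Phi_h|\le\varepsilon$. Indeed, the modified values $L\rho_j'$ are inactive there. The first arguments differ by at most $\varepsilon$ on $S_T$, and are both inactive elsewhere. We can thus glue a psh function on $\{\Phi_h<4\}$:
$$w_1=\begin{cases}w_0&\text{where }\Phi_h\le-1,\\ \max\big(w_0,(1+2\varepsilon)\Phi_h\big)&\text{where }|\Phi_h|\le1,\\ (1+2\varepsilon)\Phi_h&\text{where }\Phi_h\ge1.\end{cases}$$
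It equals $w_0$ near $x$.

Apply Proposition 3.4 with $\ell=k$, with $L=L_k\to\infty$, and with $\eta=\eta_k\to0$. Let $\Psi_k=\chi(\Phi+L_kk)+\eta_k|z|^2$, and fix a ball $B\subset\{\rho<-1\}$ centered at $0$. On each compact subset of $B\smallsetminus D$, we have $d^c\Psi_k=d^c\varphi+\eta_kd^c|z|^2$ for large $k$.

So Theorem 2.1 applies, with $U_k=\{\Phi_h<4\}$ and $U'_k=\{\Phi_h<3\}$. It gives a proper curve $\gamma:\Sigma\to\{\Phi_h<3\}$ through $x$, with jet in $\Gamma$, such that
$$\int_\Sigma\gamma^*dd^c\chi(\Phi_h)\le e^{\tau+2\kappa}(N+\kappa).$$
The subharmonic functions $w_1\circ\gamma$ and $(1+2\varepsilon)\chi(\Phi_h\circ\gamma)$ agree outside a compact subset of $\Sigma$. They therefore have the same total mass, and that of the first is at least $\sigma$. Let $\kappa\to0$. ∎

**4.2. Corollary.** *Let $T,h,\varepsilon,u,x$ be as in 4.1. If $u=\frac1m\log|\mathfrak b|+O(1)$ near $x$ for some nonzero ideal $\mathfrak b$, then*
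$$\lambda_x(u)\le(1+2\varepsilon)e^\tau\lambda_0(\varphi).$$

*Proof.* We may assume that $\mathfrak b$ vanishes at $x$. Let $c>c_x(\mathfrak b)$. By 1.1, some $\operatorname{Cont}_\nu(\mathfrak b)$, computed at $x$, has an irreducible component $\Gamma$ of codimension $A$ with $A+n\le c\nu$. This component is a cone.

Apply 4.1 with $\sigma=\nu/m$ and the test family of 1.3 (2). We get
$$\nu/m\le(1+2\varepsilon)e^\tau(1+\kappa)\,c\,\nu\,\lambda_0(\varphi).$$
Let $\kappa\to0$ and $c\to c_x(\mathfrak b)$. ∎

**4.3.** *Proof of Theorem 0.2* (1). It is enough to treat small $\varepsilon$. Indeed, $\psi^s=(1-s)\varphi+s\psi$ satisfies $\lambda_K(\psi^s)\ge s\lambda_K(\psi)$, and its distance to $\varphi$ is $s\varepsilon$. The same remark applies to $d_W$ in (2).

By compactness, it is also enough to bound $\lambda_x(\psi)$ for $x$ near a given point $0\in K$. Take $\Omega\Subset U$, and assume first that $0\in D$.

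Let $T$ be large. At points $z\in\Pi$ with $\varphi(z)\ge-T-9$, all the $|F_i(z)|$ are at least $e^{-CT}$. So, for a suitable constant $C'$ and $\delta=e^{-C'T}$, the oscillation of $\varphi$ on $B(z,2\delta)$ is at most $e^{-T}$. Put $m=e^T$, and choose $T$ so that $\varepsilon=\delta^{2n(n+2)}/m$. Then $e^{-T}$ is a fixed positive power of $\varepsilon$. Lemma 1.5 gives
$$|\psi_m-\varphi|\le CTe^{-T}\quad\text{on }\Pi\cap\{\varphi\ge-T-9\}.$$

Let $\rho(x)<-1$. If $\varphi(x)\ge-T-9$, then $\psi_m(x)$ is finite and $\lambda_x(\psi_m)=0$. Otherwise Corollary 4.2 applies to $u=\psi_m$ with $h=0$. In both cases (1.4) yields
$$\lambda_x(\psi)\le(1+CTe^{-T})\exp(C_0e^{-\alpha T})\lambda_0(\varphi)+e^{-T}\le\lambda_K(\varphi)+C\varepsilon^\beta .$$
If $0\notin D$, only the first case occurs near $0$. ∎

**4.4.** *Proof of Theorem 0.2* (2) *and* (3). We again work near a point $0\in K$. The set $W$ will be the union of finitely many local ones. Take balls $\Omega\Subset\Omega^+\Subset U$ about $0$.

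If $0\notin D$, choose $\Omega^+$ disjoint from $D$ and take $W=\Omega$. Lemma 1.5, with $\phi=\varphi+\operatorname{Re}H$, and (1.4) then give $\lambda_x(\psi)\le Cd_W(\psi)$ near $0$.

Let $0\in D$ and fix $T=T_0$. Let $W_0\Subset\Omega\smallsetminus D$ be a neighborhood of $\Pi\cap\{\varphi\ge-T-9\}$. Assume first that
$$\|\psi-\varphi\|_{L^1(W_0)}<\varepsilon_0\tag{4.4.1}$$
for a small fixed $\varepsilon_0$. Given $\varepsilon\in\,]d_{W_0}(\psi),\varepsilon_0[$, choose $H$ with $\|\psi-\varphi-\operatorname{Re}H\|_{L^1(W_0)}\le\varepsilon$. The harmonic function $\operatorname{Re}H$ has $L^1$ norm at most $2\varepsilon_0$. So it defines an admissible $h$ if $\varepsilon_0$ is small.

Apply Lemma 1.5 with $\phi=\varphi+\operatorname{Re}H$, with a fixed small $\delta$, and with $m=\delta^{2n(n+2)}/\varepsilon$. It gives $|\psi_m-\phi|\le C\varepsilon$ on $\Pi\cap\{\varphi\ge-T-9\}$. Here $\tau=0$, so the argument of 4.3 gives
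$$\lambda_x(\psi)\le\lambda_0(\varphi)+C\,d_{W_0}(\psi)\qquad\text{for }\rho(x)<-1.$$

Neither side changes when a pluriharmonic function on $\Omega$ is added to $\psi$. It therefore remains to find $W\Subset\Omega^+\smallsetminus D$, containing $W_0$, such that (4.4.1) can be achieved by such an addition whenever $d_W(\psi)$ is small.

Suppose there is no such $W$. Then there are sets $W_k$ exhausting $\Omega^+\smallsetminus D$ and counterexamples $\psi_k$ with $d_{W_k}(\psi_k)\to0$. Let $H_k$ nearly realize these infima, and put $\Theta_k=dd^c\psi_k$.

Let $\theta$ be a test form of degree $2n-2$ on $\Omega^+$ with $d\theta=0$ near $D$. Since $d^c\operatorname{Re}H_k$ is exact on $W_k$,
$$\langle\Theta_k-dd^c\varphi,\theta\rangle=\pm\int d^c(\psi_k-\varphi-\operatorname{Re}H_k)\wedge d\theta\longrightarrow0.\tag{4.4.2}$$

Take generic linear coordinates $(z',z_n)$ centered at any given point. Then (4.4.2) applies to $\theta=\theta_1(z')\theta_2(z_n)\,dV(z')$, where $\theta_1,\theta_2\ge0$ are cut-offs equal to $1$ near $0$, chosen so that $\operatorname{supp}\theta_1\times\operatorname{supp}d\theta_2$ avoids $D$. Using $n$ independent directions, we see that the masses of the $\Theta_k$ are locally bounded.

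By (4.4.2), every weak limit is supported on $D$, so it is a divisor by the support theorem. The same test forms, at regular points of $D$, show that its coefficients are those of $dd^c\varphi$. Thus $\Theta_k\to dd^c\varphi$. Along a subsequence, suitable potentials of the $\Theta_k$ then converge to $\varphi$ in $L^1(\Omega)$. This is a contradiction, and (2) is proved.

Under the hypothesis of (3), $g/f^k$ has a holomorphic logarithm on $W$. Hence $d_W(\frac1k\log|g|)=0$, and (2) applies. ∎

**4.5. Remark.** Theorem 4.1 controls every jet level at once. Let $\varphi=\log|f|$, and let $g$ be close enough to $f$ for $\log|g/f|$ to define an admissible $h$ on $S_{T_0}$. At every zero $x$ of $g$ as in 4.1, and for all $\nu$, the codimension of $\operatorname{Cont}_\nu(g)$ at $x$ is at least that of $\operatorname{Cont}_\nu(f)$ at $0$. Otherwise 1.3 (1) and 4.1, with $\varepsilon\to0$, would give $\nu\le\nu-1$.

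## §5. Optimality

Taking $\psi=(1+\varepsilon)\varphi$ shows that the linear rate in 0.2 (2) cannot be improved. The following examples concern the hypotheses and the exponent in 0.2 (1).

**5.1. Example.** Let $\varphi=g(\log|z|)$ near $0\in\mathbb C^n$, where $g$ is smooth and convex with $g'(-\infty)=1$. Define $\psi_r$ by replacing $g$, on $]-\infty,\log r]$, with its tangent at $\log r$. Put $\theta(r)=g'(\log r)-1$. Then $\psi_r$ is psh, and $0\le\varphi-\psi_r\le\theta(r)\log^+(r/|z|)$. Therefore
$$\lambda_0(\psi_r)-\lambda_0(\varphi)=\theta(r)/n,\qquad\|\psi_r-\varphi\|_{L^1}\le C\theta(r)r^{2n}.$$
This has three consequences.

(a) For $\varphi=\frac12\log(|z|^2+|z|^4)$ we have $\theta(r)\sim r^2$, so $\beta\le1/(n+1)$. The Lipschitz estimate thus fails for a vector valued $F$, even with $w=0$.

(b) For $g(t)=t-1/t$, the function $w=\varphi-\log|z|$ is continuous, and $\theta(r)=(\log r)^{-2}$. No Hölder estimate holds.

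(c) Since $\theta$ can tend to $0$ arbitrarily slowly, no modulus of semi-continuity is valid at all psh functions.

**5.2. Example.** On $\mathbb C^2$, let $\varphi=\frac12\log(|z_1|^2+|z_2|^{2k})+|z_2|^2$. This is a convex function of $(\log|z_1|,\log|z_2|)$, and $c_0(\varphi)=1+1/k$. Let $\psi_r$ be the supremum of its tangent affine functions at the points outside the bidisc $\{|z_1|<r^k,\ |z_2|<r\}$.

Then $\psi_r$ is psh and equals $\varphi$ outside the bidisc. Comparison with the tangent at the corner gives $\|\psi_r-\varphi\|_{L^1}=O(r^{2k+2})$.

The slopes of the tangents are $(1-\theta,\ k\theta+2|z_2|^2)$, where $\theta=|z_2|^{2k}/(|z_1|^2+|z_2|^{2k})$. Outside the bidisc we have $|z_2|^2\ge r^2\theta$. Hence, near $0$,
$$\psi_r\le\max\big(\log|z_1|,(k+2r^2)\log|z_2|\big)+O(1),$$
and $c_0(\psi_r)\le1+1/(k+2r^2)$. It follows that $\beta\le1/(k+1)$. So no exponent works for all $\varphi$, even in dimension $2$.

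**5.3. Remark.** For a given non-divisorial $\varphi$, our proof produces $\beta$ from a log resolution and crude derivative bounds. We have not determined its best value.
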